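# Lindenstrauss's property B holds in real dimension two and fails in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every real Banach space $X$ and every two-dimensional real normed space $Y$, the norm attaining operators are dense in $\mathcal L(X,Y)$. We also construct a separable real Banach space $X$ and an operator from $X$ to three-dimensional Euclidean space that is not a limit of norm attaining operators. Thus real $\ell_2^d$ has Lindenstrauss's property B if and only if $d\le 2$. The positive result rests on a second-order Bishop–Phelps theorem, which also gives norm attaining operators of every finite rank between any two infinite-dimensional real Banach spaces. Over the complex field, both positive results fail in rank two.

## 1. Introduction

An operator $T\in\mathcal L(X,Y)$ *attains its norm*, written $T\in\mathrm{NA}(X,Y)$, if $\|Tx\|=\|T\|$ for some unit vector $x$. A Banach space $Y$ has *property B* if $\mathrm{NA}(X,Y)$ is dense in $\mathcal L(X,Y)$ for every Banach space $X$ (Lindenstrauss [12]). The Bishop–Phelps theorem [3] says that one-dimensional spaces have property B.

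A central question, going back at least to Johnson and Wolfe [8], is whether every finite-dimensional space has property B. Equivalently, is every finite-rank operator a limit of norm attaining operators? The question is recorded as open in [9], [10] and, in 2026, in [11], where it is noted to be open even for the Euclidean plane.

**Previous results.**

- Property B holds for finite-dimensional polyhedral spaces [12], and more generally for spaces with property quasi-$\beta$ (Acosta, Aguirre and Payá [2]). In real dimension two, these results cover only polygonal unit balls.
- Jung, Martín and Rueda Zoca [9] obtained density when $Y$ is finite-dimensional, $B_{Y^*}$ has countably many extreme points up to rotations, and the norm attaining functionals on $X$ are residual.
- Property B fails for $\ell_p$, $1<p<\infty$ (Gowers [7]), and for every infinite-dimensional strictly convex space (Acosta [1]). Martín [14] found compact operators that are not limits of norm attaining operators. None of these counterexamples has finite rank.
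- Kadets, López, Martín and Werner [10, Problem 2.1] asked whether norm attaining operators of rank two even *exist* between all real Banach spaces of dimension at least two. They proved this when the norm attaining functionals on the domain contain a nontrivial cone.

**New results.**

**Theorem 1.** *Every two-dimensional real normed space has property B. Hence every operator of rank at most two between real Banach spaces is a limit of norm attaining operators of rank at most two.*

**Theorem 2.** *Let $Y$ be a real normed space of finite dimension $d\ge3$. Suppose that the norm of $Y^*$ is $C^2$ near some point at which its Hessian has rank $d-1$. Then there is a separable Banach space $X$ such that $\mathrm{NA}(X,Y)$ is not dense in $\mathcal L(X,Y)$.*

For $Y=\ell_p^d$ with $1<p<\infty$, the hypothesis holds at $(1,\dots,1)$. Therefore:

> **For $1<p<\infty$, the real space $\ell_p^d$ has property B if and only if $d\le2$.**

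Although density fails from rank three on, existence holds in every rank.

**Theorem 3.** *If $X$ and $Y$ are real Banach spaces of dimension at least $d$, where $d\in\mathbb N$, then there is a norm attaining operator $X\to Y$ of rank exactly $d$.*

The complex case is different and much simpler.

**Theorem 4.** *Every norm attaining complex-linear operator from $L_1(\mathbb T)/H_0^1$ into a strictly convex complex Banach space has rank at most one. Hence no strictly convex complex space of dimension at least two has property B.*

Theorems 1 and 3 follow from the next result. Throughout, $|\cdot|$ is the Euclidean norm on $\mathbb R^n$.

**Theorem 5 (second-order Bishop–Phelps theorem).** *Let $X$ be a real Banach space, $f\in X^*\setminus\{0\}$, and let $G:\mathbb R^n\to X^*$ be linear. Suppose that $p\in\mathbb R^n$, $a\ge0$ and $r>0$ satisfy*
$$\|f+G\theta\|\le\|f\|+p\cdot\theta+a|\theta|^2\qquad(|\theta|\le r).$$
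*Let $b>na$. Then there are triples $(f',G',p')$ arbitrarily close to $(f,G,p)$ such that $f'$ attains its norm and*
$$\|f'+G'\theta\|\le\|f'\|+p'\cdot\theta+b|\theta|^2\qquad(|\theta|\le r).$$

When $n=1$, the loss in the constant is arbitrarily small, and this is what yields Theorem 1. The factor $n$ appears because the proof controls a Laplacian rather than a Hessian. The counterexample in Theorem 2 exploits the same difference. Sections 5 and 6 are independent of Sections 2–4.

## 2. Proof of Theorem 5

We apply Ekeland's principle to $X$-valued measures on a half-space, with a penalty built from the heat kernel. Comparing the resulting measure with its evolution under a heat flow shows that its restriction to the boundary is nonzero and has a Bochner density. A value of this density is the vector at which the norm is attained. No Radon–Nikodým property is assumed.

In this section, $C$ denotes constants that may depend on the data, but not on the small parameter $\varepsilon$ introduced in §2.3.

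### 2.1. A space of measures

Choose $\alpha>a$ and $\beta>0$ with $n\alpha+\beta<b$. Let $\chi:\mathbb R^n\to[0,1]$ be smooth, equal to $0$ for $|\sigma|\le r/2$ and to $1$ for $|\sigma|\ge r$. For $M$ large enough, the function
$$\kappa(\sigma)=\|f\|+p\cdot\sigma+\alpha|\sigma|^2+M\chi(\sigma)$$
satisfies $\kappa(\sigma)>\|f+G\sigma\|$ for all $\sigma\ne0$. On $\Omega=[0,\infty)\times\mathbb R^n$ put
$$F_0(\tau,\sigma)=f+G\sigma,\qquad Q(\tau,\sigma)=\kappa(\sigma)+\beta\tau .$$
Then $Q\ge c(1+\tau+|\sigma|^2)$ for some $c>0$. The function $\|F_0\|/Q$ vanishes at infinity and attains its maximum, $1$, only at $(0,0)$.

Let $\mathcal B$ be the convex set of countably additive $X$-valued Borel measures $\nu$ on $\Omega$ with
$$\int Q\,d|\nu|\le1,$$
where $|\nu|$ is the variation of $\nu$. These measures have uniformly bounded total variation.

If $E$ is a scalar $L_1$-space, let $E(X)$ be the corresponding Bochner space. For a Bochner $|\nu|$-integrable function $\Theta:\Omega\to E$, the integral
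$$I_\Theta\nu=\int\Theta\otimes d\nu\in E(X)$$
is defined first for simple functions and then by continuity. It satisfies $\|I_\Theta\nu\|\le\int\|\Theta\|\,d|\nu|$. The scalar integral $\int\langle F,d\nu\rangle$ of an $X^*$-valued function is defined in the same way.

Choose $\varphi_j\in C_c^\infty(\mathbb R^{1+n})$ with $\sum_j\|\varphi_j\|_{C^2}\le1$, whose restrictions span a dense subspace of $C_0(\Omega)$. Write $\varphi=(\varphi_j):\Omega\to\ell_1$, and give $\mathcal B$ the metric
$$\operatorname{dist}(\lambda,\nu)=\|I_\varphi(\lambda-\nu)\|=\sum_j\Big\|\int\varphi_j\,d(\lambda-\nu)\Big\|.$$

**Lemma 2.1.** *The metric space $\mathcal B$ is complete. The map $\nu\mapsto\int\langle F_0,d\nu\rangle$ is bounded and continuous on $\mathcal B$. So is $\nu\mapsto I_\Theta\nu$, for every bounded continuous $\Theta:\Omega\to E$.*

*Proof.* Let $(\nu_k)$ be a Cauchy sequence. Since the variations are bounded, $\Lambda\phi=\lim_k\int\phi\,d\nu_k$ exists in the norm of $X$ for every $\phi\in C_0(\Omega)$. Let $m$ be a weak\* cluster point of $(|\nu_k|)$. Then $\int Q\,dm\le1$ and $\|\Lambda\phi\|\le\int|\phi|\,dm$. So $\Lambda$ extends to a contraction $L_1(m)\to X$. The measure $\nu(A)=\Lambda1_A$ satisfies $|\nu|\le m$, and therefore belongs to $\mathcal B$. Dominated convergence for series gives $\operatorname{dist}(\nu_k,\nu)\to0$.

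For $\phi\in C_c(\Omega)$, the map $\nu\mapsto\int\phi\,d\nu$ is continuous on $\mathcal B$. Both $F_0$ and $\Theta$ can be approximated, in the norm $\sup_\Omega\|\cdot\|/Q$, by finite sums of such functions $\phi$ multiplied by fixed vectors. The remaining assertions follow. ∎

### 2.2. The penalty

Let $\gamma_t(z)=(2\pi t)^{-n/2}e^{-|z|^2/(2t)}$ for $t>0$, and $\gamma_t=0$ for $t\le0$. For $t>0$ we have $\partial_t\gamma_t=\frac12\Delta\gamma_t$, and the spatial derivatives of $\gamma_t$ of order $k$ have $L_1$-norm at most $C_kt^{-k/2}$. From now on, let
$$E=L_1\big((0,\infty)\times\mathbb R^n\times\{1,\dots,n\},\ \sqrt t\,e^{-t}\,dt\,dz\big),$$
with counting measure on the last factor. Define $\psi:\Omega\to E$ by
$$\psi(\tau,\sigma)(t,z,i)=\partial_i\gamma_{t-\tau}(z-\sigma).$$

The map $\psi$ is bounded and continuous. Indeed, $k_i(t,z)=e^{-t/2}\partial_i\gamma_t(z)$ belongs to $L_1(\mathbb R^{1+n})$, translation is continuous in $L_1$, and
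$$\sqrt t\,e^{-t}\,\psi(\tau,\sigma)(t,z,i)=\big(\sqrt t\,e^{-t/2}\big)\,e^{-\tau/2}\,k_i(t-\tau,z-\sigma).$$

For $\theta\ne0$, complete $\theta/|\theta|$ to an orthonormal basis by vectors $e_2,\dots,e_n$. Let
$$V_\theta=\theta+|\theta|\sum_{i=2}^n\pm e_i,$$
with independent symmetric random signs, and put $V_0=0$. When $n=1$, simply $V_\theta=\theta$. In all cases,
$$\mathbb EV_\theta=\theta,\qquad \mathbb E\,V_\theta V_\theta^{\mathsf T}=|\theta|^2I,\qquad |V_\theta|^2=n|\theta|^2. \tag{2.1}$$

**Lemma 2.2.** *Let $\Theta$ be $\psi$ or $\varphi$. For every $\sigma\in\mathbb R^n$ there is a linear map $\Theta'_\sigma$ on $\mathbb R^n$, of norm at most $C$, such that*
$$\big\|\mathbb E\,\Theta(|\theta|^2,\sigma+V_\theta)-\Theta(0,\sigma)-\Theta'_\sigma\theta\big\|\le C|\theta|^2\qquad(\theta\in\mathbb R^n).$$
*The constant does not depend on $\sigma$.*

*Proof.* For $\varphi$, this is Taylor's formula. For $\psi$, put
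$$(\psi'_\sigma\theta)(t,z,i)=-\theta\cdot\nabla\partial_i\gamma_t(z-\sigma).$$
Its norm is at most $C|\theta|\int_0^\infty t^{-1/2}e^{-t}\,dt$.

Write $\rho=|\theta|$. On the region $t\le2\rho^2$ we estimate the three terms separately. They contribute at most
$$C\int_{\rho^2}^{2\rho^2}\frac{\sqrt t}{\sqrt{t-\rho^2}}\,dt+C\int_0^{2\rho^2}\big(1+\rho t^{-1/2}\big)\,dt\le C\rho^2 .$$
For $t>2\rho^2$, write $g_t=\partial_i\gamma_t$ and $V=V_\theta$. Taylor's formula and the heat equation give
$$g_{t-\rho^2}(\cdot-V)=g_t-V\cdot\nabla g_t+\tfrac12D^2g_t(V,V)-\tfrac12\rho^2\Delta g_t+R,$$
where
$$\|R\|_{L_1(\mathbb R^n)}\le C(\rho^3t^{-2}+\rho^4t^{-5/2})\le C\rho^3t^{-2}.$$
By (2.1), the two second-order terms cancel in expectation. So this region contributes at most $C\rho^3\int_{2\rho^2}^\infty t^{-3/2}\,dt\le C\rho^2$. ∎

### 2.3. The variational problem

Fix a small $\varepsilon>0$. By Lemma 2.1, Ekeland's principle [6] applies on $\mathcal B$ to the function
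$$\lambda\longmapsto\int\langle F_0,d\lambda\rangle-\varepsilon\|I_\psi\lambda\|.$$
It gives $\nu\in\mathcal B$ such that, with $H=I_\psi\nu$,
$$\int\langle F_0,d(\lambda-\nu)\rangle\le\varepsilon\big(\|I_\psi\lambda\|-\|H\|+\|I_\varphi(\lambda-\nu)\|\big)\qquad(\lambda\in\mathcal B).$$
Thus the convex set
$$\Big\{\Big(I_\psi\lambda,\ I_\varphi(\lambda-\nu),\ \int\langle F_0,d(\lambda-\nu)\rangle\Big):\lambda\in\mathcal B\Big\}$$
misses the open strict epigraph of the continuous convex function
$$(w_1,w_2)\longmapsto\varepsilon(\|w_1\|-\|H\|+\|w_2\|).$$
It also contains the point $(H,0,0)$ of the graph of this function. By Hahn–Banach separation, there are $\xi_1\in E(X)^*$ and $\xi_2\in\ell_1(X)^*$, of norm at most one, such that $\xi_1(H)=\|H\|$ and
$$\int\langle F_0,d(\lambda-\nu)\rangle\le\varepsilon\,\xi_1\big(I_\psi(\lambda-\nu)\big)+\varepsilon\,\xi_2\big(I_\varphi(\lambda-\nu)\big)\qquad(\lambda\in\mathcal B).$$

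Define a norm continuous function $F:\Omega\to X^*$ by
$$F(\omega)(x)=F_0(\omega)(x)-\varepsilon\,\xi_1(\psi(\omega)\otimes x)-\varepsilon\,\xi_2(\varphi(\omega)\otimes x). \tag{2.2}$$
Then $\sup_\Omega\|F-F_0\|\le C\varepsilon$, and $\nu$ maximizes $\int\langle F,d\lambda\rangle$ over $\lambda\in\mathcal B$. Let $\mu$ be the maximum value. The corresponding supremum for $F_0$ is $1$, so $|\mu-1|\le C\varepsilon$.

Testing with $\lambda=x\delta_\omega/Q(\omega)$, $x\in B_X$, gives
$$\|F(\omega)\|\le\mu Q(\omega)\qquad(\omega\in\Omega). \tag{2.3}$$
Hence
$$\mu=\int\langle F,d\nu\rangle\le\int\|F\|\,d|\nu|\le\mu\int Q\,d|\nu|\le\mu,$$
and equality holds throughout. It follows that $\int Q\,d|\nu|=1$ and
$$\int_A\langle F,d\nu\rangle=\mu\int_AQ\,d|\nu|\qquad\text{for every Borel set }A\subset\Omega. \tag{2.4}$$
Moreover, $|\nu|$ is carried by the closed set $\{\|F\|=\mu Q\}$, on which $\|F_0\|/Q\ge1-C\varepsilon$. Consequently, as $\varepsilon\to0$,
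$$\text{the support of }\nu\text{ shrinks to }(0,0),\qquad |\nu|(\Omega)\to1/\|f\|. \tag{2.5}$$

### 2.4. Comparison with a heat flow

Let $Z$ be a standard Gaussian vector in $\mathbb R^n$. For $0<s<1$, define
$$(P_s\Theta)(\tau,\sigma)=\mathbb E\,\Theta\big((\tau-s)_+,\ \sigma+\sqrt{(s-\tau)_+}\,Z\big).$$
Thus a point moves towards the boundary $\Omega_0=\{\tau=0\}$ at unit speed, and diffuses along the boundary after reaching it. With $K=\frac12\sup|\Delta\kappa|$, we have
$$P_sF_0=F_0,\qquad \|P_s\varphi-\varphi\|\le Cs,\qquad P_sQ-Q\le K(s-\tau)_+-\beta\min(s,\tau). \tag{2.6}$$
Let $U_s$ be the bounded operator on $E$, or on $E(X)$, given by $(U_sw)(t,z,i)=w(t+s,z,i)$. The semigroup property of $\gamma_t$ gives the exact identity
$$P_s\psi=U_s\psi. \tag{2.7}$$

Define a measure $\nu_s$ by $\nu_s(A)=\int P_s1_A\,d\nu$. Then $|\nu_s|(A)\le\int P_s1_A\,d|\nu|$. Integrating a function against $\nu_s$ is the same as integrating its image under $P_s$ against $\nu$. So (2.3) and (2.4) give
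$$\int\langle F,d(\nu_s-\nu)\rangle\le\mu\int(P_sQ-Q)\,d|\nu|.$$
By (2.2), (2.6), (2.7) and $\xi_1(H)=\|H\|$, the left side is at least $\varepsilon(\|H\|-\|U_sH\|)-C\varepsilon s$. Therefore
$$\varepsilon\big(\|H\|-\|U_sH\|\big)\le\mu\int\big[K(s-\tau)_+-\beta\min(s,\tau)\big]\,d|\nu|+C\varepsilon s. \tag{2.8}$$

Put $N(t)=\sum_i\int_{\mathbb R^n}\|H(t,z,i)\|\,dz$. Since $\sqrt{t-s}\le\sqrt t-s/(2\sqrt t)$ for $t\ge s$,
$$\|U_sH\|=e^s\int_s^\infty\sqrt{t-s}\,e^{-t}N(t)\,dt\le e^s\|H\|-\frac s2\int_s^\infty t^{-1/2}e^{-t}N(t)\,dt .$$
Also $\|H\|\le C$. Insert these estimates in (2.8), divide by $s$, and let $s\downarrow0$. Monotone and dominated convergence yield
$$\frac\varepsilon2\int_0^\infty t^{-1/2}e^{-t}N(t)\,dt+\mu\beta\,|\nu|(\Omega\setminus\Omega_0)\le\mu K\,|\nu|(\Omega_0)+C\varepsilon. \tag{2.9}$$

If $|\nu|(\Omega_0)=0$, then (2.9) gives $\mu\beta|\nu|(\Omega)\le C\varepsilon$, which contradicts (2.5) for small $\varepsilon$. Hence, for all small $\varepsilon$,
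$$|\nu|(\Omega_0)>0\qquad\text{and}\qquad\int_0^1t^{-1/2}N(t)\,dt<\infty. \tag{2.10}$$

### 2.5. The boundary measure has a density

The following argument is modelled on the classical embedding of the Besov space $B^0_{1,1}$ into $L_1$. For $t>0$, set
$$v_t=\int\gamma_{t-\tau}(\cdot-\sigma)\otimes d\nu(\tau,\sigma)\in L_1(\mathbb R^n;X).$$
For almost every $t$, the distributional derivative $\partial_iv_t$ equals $H(t,\cdot,i)$. To see this, test against products of a test function of $t$ and a test function of $z$, apply Fubini's theorem, and use a countable dense family of test functions of $z$.

For such $t$, we have $\|v_t(\cdot-y)-v_t\|_1\le|y|N(t)$ for all $y\in\mathbb R^n$. Hence $\|\gamma_u*v_t-v_t\|_1\le C\sqrt u\,N(t)$ for $u>0$. If $t'>t$, then
$$v_{t'}-\gamma_{t'-t}*v_t=\int_{\{t\le\tau<t'\}}\gamma_{t'-\tau}(\cdot-\sigma)\otimes d\nu .$$
Therefore
$$\|v_{t'}-v_t\|_1\le C\sqrt{t'-t}\,N(t)+|\nu|\{t\le\tau<t'\}. \tag{2.11}$$

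By (2.10), we can choose $t_k\in(2^{-k-1},2^{-k})$, outside the exceptional null set, with $\sum_k\sqrt{t_k}\,N(t_k)<\infty$. Apply (2.11) with $t=t_k$ and $t'=t_{k-1}$. The right sides are summable, so $v_{t_k}$ converges in $L_1(\mathbb R^n;X)$ to some $v$. For $\phi\in C_c(\mathbb R^n)$, dominated convergence gives
$$\int\phi v\,d\sigma=\lim_k\int_{\{\tau<t_k\}}(\gamma_{t_k-\tau}*\phi)(\sigma)\,d\nu=\int_{\Omega_0}\phi(\sigma)\,d\nu .$$
Thus the restriction of $\nu$ to $\Omega_0$ is $v(\sigma)\,d\sigma$, and its variation is $\|v(\sigma)\|\,d\sigma$.

### 2.6. Conclusion

By (2.4),
$$F(0,\sigma)\big(v(\sigma)\big)=\mu\kappa(\sigma)\|v(\sigma)\|\qquad\text{for almost every }\sigma.$$
By (2.10), we can choose a point $\sigma_0$ where this holds, $v(\sigma_0)\ne0$, and $(0,\sigma_0)$ lies in the support of $\nu$. Put $f'=F(0,\sigma_0)$. By (2.3), **$f'$ attains its norm**, and $\|f'\|=\mu\kappa(\sigma_0)$.

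Lemma 2.2 and (2.2) give a linear map $G':\mathbb R^n\to X^*$ with $\|G'-G\|\le C\varepsilon$ and
$$\big\|f'+G'\theta-\mathbb EF(|\theta|^2,\sigma_0+V_\theta)\big\|\le C\varepsilon|\theta|^2 .$$
Set $p'=\mu(p+2\alpha\sigma_0)$. By (2.5), $\sigma_0\to0$ as $\varepsilon\to0$, and so $(f',G',p')\to(f,G,p)$.

Let $r_1=r/(4\sqrt n)$, and take $\varepsilon$ so small that $|\sigma_0|\le r/4$. For $|\theta|\le r_1$, the point $\sigma_0+V_\theta$ lies in the ball where $\kappa$ is quadratic. By (2.3) and (2.1),
$$\begin{aligned}
\|f'+G'\theta\|&\le\mu\,\mathbb EQ(|\theta|^2,\sigma_0+V_\theta)+C\varepsilon|\theta|^2\\
&=\|f'\|+p'\cdot\theta+\big(\mu(n\alpha+\beta)+C\varepsilon\big)|\theta|^2 .
\end{aligned}$$
The last coefficient is less than $b$ for small $\varepsilon$.

For $r_1\le|\theta|\le r$, the triple $(f,G,p)$ satisfies the required inequality with margin at least $(b-a)r_1^2$. So $(f',G',p')$ also satisfies it when $\varepsilon$ is small. This proves Theorem 5. ∎

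## 3. Two-dimensional ranges

We first show that small translations in the range are harmless.

**Lemma 3.1.** *Let $X,Y$ be nonzero real Banach spaces, $T\in\mathcal L(X,Y)$ and $y\in Y$. Suppose that $x\mapsto\|Tx+y\|$ attains its maximum over $B_X$ at a unit vector $x_0$. Then there is $S\in\mathrm{NA}(X,Y)$ with $\|S-T\|\le2\|y\|$.*

*Proof.* Write $Tx_0+y=Me$ with $M\ge0$ and $\|e\|=1$. Choose $x^*\in X^*$ with $\|x^*\|=x^*(x_0)=1$, and put
$$Sx=Tx+x^*(x)\,(y+\|y\|e).$$
If $x\in B_X$ and $t=x^*(x)\ge0$, then
$$\|Sx\|=\big\|(Tx+y)-(1-t)y+t\|y\|e\big\|\le M+\|y\|,$$
with equality at $x_0$. Replacing $x$ by $-x$ covers the case $t<0$. ∎

Next we move a contact point of two convex functions so that two parabolas fit between them. This is a one-dimensional form of the Jensen–Ishii argument from viscosity theory; see [4].

**Lemma 3.2.** *Let $h,k:\mathbb R\to\mathbb R$ be convex and Lipschitz, with*
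$$\min(k-h)=0,\qquad \liminf_{|s|\to\infty}\frac{k(s)-h(s)}{|s|}>0.$$
*There are arbitrarily small real numbers $c_0,c_1,c_2$ for which $\tilde k(s)=k(s+c_2)-c_0-c_1s$ has the following properties.*

1. *We have $h\le\tilde k$, with equality at exactly one point $s_0$.*
2. *There are $p\in\mathbb R$, $0\le a<b$ and $r>0$ such that, for $|\theta|\le r$,*
$$h(s_0+\theta)\le h(s_0)+p\theta+a\theta^2,\qquad h(s_0)+p\theta+b\theta^2\le\tilde k(s_0+\theta).$$

*Proof.* For small $\rho>0$, consider the Moreau envelope
$$k_\rho(s)=\min_u\Big(k(s+u)+\frac{u^2}{2\rho}\Big).$$
It is convex and has a $1/\rho$-Lipschitz derivative. Both $k_\rho-k$ and the minimizing $u$ are $O(\rho)$, uniformly in $s$.

Put $\Gamma=k_\rho-h$. For $c$ in an open interval about $0$, the convex function
$$\Gamma^*(c)=\max_s\,(cs-\Gamma(s))$$
is finite, and $\Gamma^*(0)=O(\rho)$. Choose a maximizer $s_c$ for each such $c$. It is a subgradient of $\Gamma^*$ at $c$, so $s_c$ is nondecreasing in $c$.

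At $s_c$, the convex function $h$ is touched from above by the differentiable function $k_\rho(s)-cs+\Gamma^*(c)$. Hence $h'(s_c)$ exists and equals $k_\rho'(s_c)-c$. Since $h'$ is monotone, for $c<c'$ we get
$$c'-c\le k_\rho'(s_{c'})-k_\rho'(s_c)\le(s_{c'}-s_c)/\rho .$$
So $c\mapsto s_c$ has a Lipschitz inverse, and preimages of null sets are null. We may therefore choose an arbitrarily small $c_1$ such that $c\mapsto s_c$ is differentiable at $c_1$ and $h$ has a second-order Taylor expansion at the point $s_{c_1}$. From now on, call this point $s_0$.

For some $A>0$ and all small $u$,
$$\Gamma^*(c_1+u)-\Gamma^*(c_1)\le u\,s_{c_1+u}\le us_0+Au^2 .$$
By the definition of $\Gamma^*$, it follows that
$$\Gamma(s_0+\theta)-\Gamma(s_0)-c_1\theta\ge u\theta-Au^2$$
for all $\theta$ and all small $u$. Thus the left side is positive for $\theta\ne0$, and is at least $\theta^2/(4A)$ for small $\theta$.

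Let $c_2$ be the minimizer in the definition of $k_\rho(s_0)$, and put $c_0=-\Gamma^*(c_1)-c_2^2/(2\rho)$. Taking $\rho$ and then $c_1$ small makes all three constants small. Moreover,
$$\tilde k(s)-h(s)\ge\Gamma(s)-\Gamma(s_0)-c_1(s-s_0),$$
with equality at $s_0$. This proves (1).

Finally, write $h(s_0+\theta)=h(s_0)+p\theta+a_0\theta^2+o(\theta^2)$, where $a_0\ge0$. Then (2) holds for any $a_0<a<b<a_0+1/(4A)$ and sufficiently small $r$. ∎

**Proof of Theorem 1.** Let $\dim Y=2$, let $T\in\mathcal L(X,Y)$ have norm one, and fix $\delta>0$.

Choose a unit vector in $\overline{T(B_X)}$ and a functional norming it. Use dual coordinates on $Y$ and $Y^*$ in which both are $(1,0)$. Write $T=(f,g)$, and let $q$ be the norm of $Y^*$. Then
$$\|tf+sg\|\le q(t,s),\qquad |t|\le q(t,s),\qquad \|f\|=q(1,0)=1 .$$
Put
$$h(s)=\|f+sg\|,\qquad k(s)=(1+\delta)q(1,s)-\delta .$$
We have $k(s)-h(s)\ge\delta(q(1,s)-1)\ge0$ and $k(0)=h(0)$. So Lemma 3.2 applies. With its notation, set
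$$\tilde q(t,s)=(1+\delta)q(t,s+c_2t),\qquad y=(\delta+c_0,\,c_1)\in Y.$$
Thus $\tilde k(s)=\tilde q(1,s)-\langle(1,s),y\rangle$.

If the $c_i$ are small enough, then
$$\|T^*\xi\|+\langle\xi,y\rangle\le\tilde q(\xi)\qquad(\xi\in Y^*), \tag{3.1}$$
with equality only on the ray through $(1,s_0)$. For $\xi=(t,s)$ with $t>0$, this is Lemma 3.2(1). For $t\le0$, the inequality has margin at least $\delta q(\xi)$ when all the $c_i$ vanish, so it remains strict for small $c_i$ and $\xi\neq0$.

Similarly, $\tilde q(\xi)-\langle\xi,y\rangle\ge q(\xi)/2$ for small $c_i$. In particular, $h(s_0)=\tilde k(s_0)>0$.

Apply Theorem 5 with $n=1$ to $f_0=f+s_0g$ and $G\theta=\theta g$, using the numbers $p,a,b,r$ of Lemma 3.2. We obtain $(f_0',g',p')$, arbitrarily close to $(f_0,g,p)$, with $f_0'$ norm attaining. Define $T'=(f_0'-s_0g',\,g')$, and define $y'\in Y$ by
$$\langle(1,s_0+\theta),\,y'-y\rangle=\|f_0\|-\|f_0'\|+(p-p')\theta\qquad(\theta\in\mathbb R).$$
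Then $(T',y')$ is arbitrarily close to $(T,y)$. For $\xi=(1,s_0+\theta)$ with $|\theta|\le r$,
$$\|T'^*\xi\|+\langle\xi,y'\rangle\le\|f_0\|+p\theta+b\theta^2+\langle\xi,y\rangle\le\tilde q(\xi),$$
with equality at $\theta=0$. In the remaining directions, (3.1) is uniformly strict by compactness. So, if the approximation is close enough,
$$\|T'^*\xi\|+\langle\xi,y'\rangle\le\tilde q(\xi)\qquad\text{for all }\xi\in Y^*.$$

The norm $\tilde q$ is dual to $z\mapsto\|Lz\|/(1+\delta)$, where $L(z_1,z_2)=(z_1-c_2z_2,\,z_2)$. Therefore
$$\|LT'x+Ly'\|\le1+\delta\qquad(x\in B_X),$$
and equality holds at any unit vector $x_0$ with $f_0'(x_0)=\|f_0'\|$.

Lemma 3.1 gives a norm attaining operator within $2\|Ly'\|$ of $LT'$. If the $c_i$ are small enough and the approximation is close enough, this operator is within $3\delta$ of $T$. Hence $Y$ has property B.

The last assertion of Theorem 1 follows by regarding an operator as a map into its range, using the Bishop–Phelps theorem in rank one. ∎

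## 4. Norm attaining operators of every finite rank

**Proof of Theorem 3.** The case $d=1$ follows from the Hahn–Banach theorem. Let $d=n+1\ge2$.

Choose an injective operator $J:\ell_2^{1+n}\to X^*$ of norm one. After an orthogonal change of variables, $\|J(1,0)\|=1$. With $f=J(1,0)$ and $G\theta=J(0,\theta)$, we have
$$\|f+G\theta\|\le\sqrt{1+|\theta|^2}\le1+|\theta|^2/2.$$
Apply Theorem 5 and rescale. We obtain a norm attaining $f'$ of norm one, together with $G'$, $p'$ and $b>0$, such that $(t,\theta)\mapsto tf'+G'\theta$ is injective and
$$\|f'+G'\theta\|\le1+p'\cdot\theta+b|\theta|^2\qquad(|\theta|\le1).$$

Define $R:X\to\mathbb R^n$ by
$$\theta\cdot Rx=(G'\theta)(x)-(p'\cdot\theta)f'(x).$$
Suppose that $x\in B_X$ and $f'(x)=1-u$ with $0\le u\le1$. Then
$$\theta\cdot Rx\le(1+|p'|)u+b|\theta|^2\qquad(|\theta|\le1).$$
Take $|\theta|=\sqrt u$, or let $\theta\to0$ if $u=0$. This gives $|Rx|\le M\sqrt u$, where $M=1+|p'|+b$. Hence
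$$f'(x)^2+M^{-2}|Rx|^2\le(1-u)^2+u\le1.$$
By symmetry, the left side is at most $1$ on all of $B_X$. So $S=(f',R/M):X\to\ell_2^d$ is surjective, has norm one, and attains its norm at a point $x_0$ where $f'$ does.

To pass to $Y$, we argue as in [10, Remark 2.2]. Take an injective operator $A:\ell_2^d\to Y$. Choose an orthogonal map $O$ carrying $Sx_0$ to a point where $A$ attains its norm. Then $AOS$ attains its norm and has rank $d$. ∎

## 5. The counterexample

The construction combines two classical facts. The first, used by Lindenstrauss [12], is that a point of the unit ball of $c_0$ can be moved in both directions in every sufficiently late coordinate. The second is that, in two or more variables, the Laplacian does not control the Hessian in the uniform norm (see [5]). We need the following form of it. Matrices carry the operator norm.

**Lemma 5.1.** *Let $n\ge2$, let $U\subset\mathbb R^n$ be an open ball with centre $z$, and let $\varepsilon>0$. There is $\zeta\in C_c^\infty(U)$ with*
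$$\sup\|D^2\zeta\|\le\tfrac13,\qquad \|D^2\zeta(z)\|=\tfrac14,\qquad \sup|\Delta\zeta|\le\varepsilon .$$

*Proof.* Assume that $z=0$ and that $U$ has radius $2\rho$. Let $P(\sigma)=(\sigma_1^2-\sigma_2^2)/8$. Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $R\ge1$, put
$$\chi_R(\sigma)=\chi\big(R^{-1}\log(|\sigma|/\rho)\big),\qquad \chi_R(0)=1,\qquad\zeta=\chi_RP.$$
We have $|\nabla\chi_R|\le C/(R|\sigma|)$ and $\|D^2\chi_R\|\le C/(R|\sigma|^2)$. Hence $D^2\zeta=\chi_RD^2P+O(1/R)$ uniformly. Also $\zeta=P$ near $0$, $\Delta P=0$ and $\|D^2P\|=1/4$. It suffices to take $R$ large. ∎

**Proof of Theorem 2.** Write $d=n+1$, so that $n\ge2$. Let $q$ be the norm of $Y^*$.

*Step 1: coordinates.* Let $\xi_0$ be the point in the hypothesis, normalized so that $q(\xi_0)=1$. The Hessian of $q$ at $\xi_0$ has kernel $\mathbb R\xi_0$, so it is positive definite on $\ker q'(\xi_0)$. We may therefore choose linear coordinates $\xi=(t,\sigma)\in\mathbb R\times\mathbb R^n$ on $Y^*$ such that $\xi_0=(1,0)$ and $k(\sigma)=q(1,\sigma)$ satisfies
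$$k(0)=1,\qquad\nabla k(0)=0,\qquad D^2k(0)=I.$$
By convexity, $q(t,\sigma)>|t|$ whenever $\sigma\ne0$.

Put $\eta=1/(100n)$. Choose $0<r\le\sqrt\eta$ such that $k$ is $C^2$ near $\Sigma=\{|\sigma|\le r\}$ and $\|D^2k-I\|\le\eta$ on $\Sigma$.

*Step 2: the space $X$.* Let $W$ consist of the pairs $w=(u,(\phi_j)_{j\ge1})$ such that:

- $u\in C^2(\mathbb R^n)$ vanishes outside $\Sigma$;
- $\phi_j\in C(\Sigma)$ and $\|\phi_j\|_\infty\to0$;
- $\Delta u=\eta\sum_{j\ge1}2^{-j}\phi_j$ on $\Sigma$.

With the norm
$$\|w\|=\max\Big\{2\sup\|D^2u\|,\ \sup_j\|\phi_j\|_\infty\Big\},$$
$W$ is a separable Banach space. For $w\in B_W$ we have $|\Delta u|\le\eta$. Taylor's formula from the boundary of $\Sigma$ also gives $|u|\le r^2/4\le\eta$.

For $w\in B_W$, define a positively homogeneous function on $Y^*$ by
$$h_w(t,\sigma)=(1-\eta)q(t,\sigma)+\eta|t|+t\,u(\sigma/t),$$
where the last term is $0$ when $t=0$. This function depends affinely on $w$, and
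$$(1-2\eta)q\le h_w\le(1+\eta)q,\qquad h_{-w}(-\xi)=h_w(\xi). \tag{5.1}$$

Each $h_w$ is convex. Outside the closed double cone $\{|\sigma|\le r|t|\}$, it agrees with the convex function $h_0$. Near a nonzero point of that cone, it is the homogeneous extension of one of the functions $(1-\eta)k+\eta\pm u$. Their Hessians on $\Sigma$ are at least $\big((1-\eta)^2-\frac12\big)I$, which is positive definite. Thus $h_w$ is locally convex away from the origin, and therefore convex by continuity.

Consequently, $h_w$ is the support function of the compact convex set
$$K_w=\{y\in Y:\langle\xi,y\rangle\le h_w(\xi)\text{ for all }\xi\in Y^*\}.$$
The set
$$B=\{(y,w)\in Y\times W:\ w\in B_W,\ y\in K_w\}$$
is closed and convex. By (5.1), it is symmetric and
$$(1-2\eta)B_Y\times B_W\subset B\subset(1+\eta)B_Y\times B_W.$$
Let $X$ be $Y\oplus W$ with unit ball $B$, and define
$$T:X\to Y,\qquad T(y,w)=y.$$
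Since $h_0(\xi_0)=1$, we have $1\le\|T\|\le1+\eta$. We show that no operator sufficiently close to $T$ attains its norm.

*Step 3: consequences of norm attainment.* Suppose that $S(y,w)=Ay+Rw$ attains its norm and is close to $T$. Then $A$ is close to the identity of $Y$, and $R$ is close to $0$. Put
$$q_S(\xi)=\|S\|\,q\big((A^*)^{-1}\xi\big).$$
Apply the functional $(A^*)^{-1}\xi$ to $S(y,w)$ and take the maximum over $y\in K_w$. This gives
$$h_w(\xi)+\langle\xi,A^{-1}Rw\rangle\le q_S(\xi)\qquad(w\in B_W,\ \xi\in Y^*). \tag{5.2}$$
Since $S$ attains its norm, equality holds for some $w\in B_W$ and some $\xi\ne0$.

On the set $\{|\sigma|\ge r|t|\}$ we have $h_w=h_0\le(1-c)q$, for a constant $c>0$. Also $q_S\to\|T\|q\ge q$, uniformly on the unit sphere, as $S\to T$. So equality in (5.2) cannot occur at a nonzero point of this set when $S$ is close enough to $T$. By homogeneity and the symmetry in (5.1), equality occurs at a point
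$$\xi=(1,z),\qquad |z|<r.$$
Furthermore, $q_S(1,\cdot)\to\|T\|k$ in $C^2(\Sigma)$ as $S\to T$. Since $(1+\eta)^2<1+3\eta$, we may assume that
$$D^2_\sigma\,q_S(1,\sigma)\le(1+3\eta)I\qquad(\sigma\in\Sigma).$$

Let $\mathcal F$ be the nonempty set of $w\in B_W$ for which equality holds in (5.2) at $\xi=(1,z)$. The left side of (5.2) is affine in $w$, so $\mathcal F$ is a face of $B_W$.

Let $w=(u,(\phi_j))\in\mathcal F$. Comparing Hessians in (5.2) at the contact point $z$ gives
$$D^2u(z)\le\big(1+3\eta-(1-\eta)^2\big)I\le5\eta I .$$
On the other hand, the trace of $D^2u(z)$ is at least $-\eta$. All its eigenvalues therefore lie in $[-5n\eta,5\eta]$. We have proved that
$$\|D^2u(z)\|\le\tfrac1{20}\qquad\text{for every }(u,(\phi_j))\in\mathcal F. \tag{5.3}$$

*Step 4: the contradiction.* Fix $w=(u,(\phi_j))\in\mathcal F$. By (5.3) and continuity, there is an open ball $U\subset\Sigma$, centred at $z$, on which $\|D^2u\|\le1/6$. Choose $m$ with $\|\phi_m\|_\infty\le1/2$. Take $\zeta$ from Lemma 5.1 with $\varepsilon=\eta2^{-m-1}$.

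Let $w'=(\zeta,(\phi_j'))\in W$, where $\phi'_m=2^m\eta^{-1}\Delta\zeta$ and all the other $\phi_j'$ vanish. Then
$$\sup\|D^2(u\pm\zeta)\|\le\tfrac12,\qquad\|\phi_m\pm\phi_m'\|_\infty\le1.$$
Hence $w\pm w'\in B_W$. Since $\mathcal F$ is a face containing their midpoint, both points belong to $\mathcal F$. Now (5.3) gives
$$\tfrac14=\|D^2\zeta(z)\|\le\tfrac12\big(\|D^2(u+\zeta)(z)\|+\|D^2(u-\zeta)(z)\|\big)\le\tfrac1{20},$$
a contradiction. ∎

## 6. Complex scalars

The space $X=L_1(\mathbb T)/H^1_0$ is the standard predual of $H^\infty$. It is also the setting of Lomonosov's counterexample [13] to the complex Bishop–Phelps theorem for convex sets.

**Proof of Theorem 4.** We first recall that every coset $[u]\in X$ has a representative of minimal norm. Indeed, take a minimizing sequence $u+h_k$ with $h_k\in H_0^1$. By the F. and M. Riesz theorem, every weak\* cluster point of $(h_k)$ in the space of measures belongs to $H_0^1$. Weak\* lower semicontinuity of the norm gives the claim.

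Let $Y$ be strictly convex, and let $T:X\to Y$ be norm attaining, with $\|T\|=1$. Choose $u\in L_1(\mathbb T)$ with $\|u\|_1=\|T[u]\|=1$. For a measurable set $A\subset\mathbb T$, write $m(A)=\int_A|u|$. Then
$$T[u]=T[u1_A]+T[u1_{\mathbb T\setminus A}],$$
and the two summands have norms at most $m(A)$ and $1-m(A)$. Strict convexity gives
$$T[u1_A]=m(A)\,T[u].$$

Suppose that $y^*\in Y^*$ annihilates $T[u]$. Then $g=T^*y^*\in H^\infty$ satisfies $\int_Agu=0$ for every $A$. So $g$ vanishes almost everywhere on the set $\{u\ne0\}$, which has positive measure. By the boundary uniqueness theorem for $H^\infty$, $g=0$. Therefore the range of $T$ is spanned by $T[u]$.

The operators of rank at most one form a closed subset of $\mathcal L(X,Y)$, and this subset is proper when $\dim Y\ge2$. Hence such a space $Y$ fails property B. ∎

## References

1. M. D. Acosta, *Denseness of norm attaining operators into strictly convex spaces*, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 1107–1114.
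2. M. D. Acosta, F. J. Aguirre and R. Payá, *A new sufficient condition for the denseness of norm attaining operators*, Rocky Mountain J. Math. 26 (1996), 407–418.
3. E. Bishop and R. R. Phelps, *A proof that every Banach space is subreflexive*, Bull. Amer. Math. Soc. 67 (1961), 97–98.
4. M. G. Crandall, H. Ishii and P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992), 1–67.
5. K. de Leeuw and H. Mirkil, *A priori estimates for differential operators in $L_\infty$ norm*, Illinois J. Math. 8 (1964), 112–124.
6. I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974), 324–353.
7. W. T. Gowers, *Symmetric block bases of sequences with large average growth*, Israel J. Math. 69 (1990), 129–151.
8. J. Johnson and J. Wolfe, *Norm attaining operators*, Studia Math. 65 (1979), 7–19.
9. M. Jung, M. Martín and A. Rueda Zoca, *Residuality in the set of norm attaining operators between Banach spaces*, J. Funct. Anal. 284 (2023); arXiv:2203.04023.
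10. V. Kadets, G. López, M. Martín and D. Werner, *Norm attaining operators of finite rank*, in *The Mathematical Legacy of Victor Lomonosov*, De Gruyter, 2020; arXiv:1905.08272.
11. S. K. Kim, H. J. Lee, M. Martín and Ó. Roldán, *The Bishop–Phelps–Bollobás property for the numerical radius: a Zizler-type approach*, arXiv:2604.06625 (2026).
12. J. Lindenstrauss, *On operators which attain their norm*, Israel J. Math. 1 (1963), 139–148.
13. V. Lomonosov, *A counterexample to the Bishop–Phelps theorem in complex spaces*, Israel J. Math. 115 (2000), 25–28.
14. M. Martín, *Norm-attaining compact operators*, J. Funct. Anal. 267 (2014), 1585–1592.
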